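\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
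\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}\ }

\title{Almost sure absence of blow-up by transport noise for the 3D Navier--Stokes equation with no-slip boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the velocity formulation of the 3D Navier--Stokes equation with Stratonovich transport noise, in an arbitrary bounded domain with no-slip boundary conditions. We construct a single noise, with deterministic time-independent coefficients, for which the equation is globally well posed with probability one, for every viscosity, every finite-energy datum and every force in $L^1_tL^2_x$. The solution satisfies the usual energy equality and lies in $L^q_tL^\infty_x$ for all $q<\infty$. If the force is in $L^r_tL^2_x$ with $r>1$, the velocity is continuous for all positive times. The same noise gives bounds uniform in the viscosity and convergence to a unique global solution of the stochastic Euler equation.

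The noise is rough in space. It vanishes outside a set of arbitrarily small measure and can be made arbitrarily small in $L^p$ for any $p<2$, whereas no noise that is square integrable on some ball can give the same estimate. Leray--Hopf solutions driven by its smooth partial sums converge to our solution. The proof arranges the transport fields along thin linkages, so that the form domain of the It\^o--Stratonovich corrector is dense in the energy space and consists of bounded functions.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $D\subset\R^3$ be a bounded connected open set, with no regularity assumed on $\partial D$. This paper concerns the Navier--Stokes (NS) equation with transport noise and no-slip boundary conditions
\begin{equation}\label{NS}
\begin{cases}
\mathrm du+\mathrm P[(u\cdot\nabla)u-\nu\Delta u]\dd t=f\dd t+\sum_{k\ge1}\mathrm P(\sigma_k\cdot\nabla)u\circ\mathrm dB^k_t,\\
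\dive u=0,\qquad u|_{\partial D}=0,\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
The $B^k$ are independent real Brownian motions, and the noise is taken in the Stratonovich sense. We write $\DD$ for the smooth divergence-free fields with compact support in $D$, $H$ and $V$ for the closures of $\DD$ in $L^2$ and $H^1_0$, and $\mathrm P$ for the orthogonal projection onto $H$. The data $u_0\in H$ and $f\in L^1_{\loc}([0,\infty);H)$ are deterministic. With $\|\cdot\|$ the $L^2$-norm, we set
\[R_T:=\|u_0\|+\int_0^T\|f\|\dd t.\]

\subsection{The noise structure}
The coefficients $\sigma_k$ are fixed elements of $\DD$. Define
\[W(t,x):=\sum_k\sigma_k(x)B^k_t,\qquad \kappa(x):=\sum_k|\sigma_k(x)|^2,\qquad L_kv:=\mathrm P(\sigma_k\cdot\nabla)v.\]
For $1\le p<\infty$, the field $W$ is a Wiener process in $L^p(D)$ exactly when $\sqrt\kappa\in L^p$. Each $L_k$ is skew-symmetric, so the formal energy balance is that of the deterministic equation:
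\begin{equation}\label{energy}
\|u(t)\|^2+2\nu\int_0^t\|\nabla u\|^2\dd s=\|u_0\|^2+2\int_0^t\la f,u\ra\dd s.
\end{equation}
The It\^o--Stratonovich corrector is $\frac12\sum_kL_k^2$. The natural space for \eqref{NS} is the one on which both the viscous term and the corrector have finite energy,
\[\V:=\Big\{v\in V\,\Big|\,[v]^2:=\sum_k\|L_kv\|^2<\infty\Big\},\qquad\|v\|_\V^2:=\|\nabla v\|^2+[v]^2.\]
If $\kappa$ is bounded, then $\V=V$.

\subsection{The main results and literature review}
We use the standard variational notion of solution.

\begin{definition}\label{defsol}
Let $\nu>0$. A \emph{solution} of \eqref{NS} is an adapted process with paths in $C([0,\infty);H)\cap L^2_{\loc}([0,\infty);\V)$ such that, for each $\varphi\in\V$, almost surely for all $t\ge0$,
\begin{multline}\label{weak}
\la u(t),\varphi\ra+\int_0^t\Big(\nu\la\nabla u,\nabla\varphi\ra+\frac12\sum_k\la L_ku,L_k\varphi\ra+\la(u\cdot\nabla)u,\varphi\ra\Big)\dd s\\
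=\la u_0,\varphi\ra+\int_0^t\la f,\varphi\ra\dd s+\sum_k\int_0^t\la L_ku,\varphi\ra\dd B^k_s.
\end{multline}
When only finitely many $\sigma_k$ are non-zero, a \emph{Leray--Hopf solution} is an adapted process on some stochastic basis, weakly continuous in $H$ and with paths in $L^2_{\loc}([0,\infty);V)$, which satisfies \eqref{weak}, and \eqref{energy} with ``$\le$'' in place of ``$=$''.
\end{definition}

Leray--Hopf solutions exist by the Galerkin method, as in \cite{FG95}. Our first theorem is the following.

\begin{theorem}\label{MT}
For every $\epsilon\in(0,1)$ there is a sequence $\{\sigma_k\}\subset\DD$, depending only on $D$ and $\epsilon$, with
\begin{equation}\label{small}
\Big|\bigcup_k\supp\sigma_k\Big|\le\epsilon,\qquad\|\sqrt\kappa\|_{2-\epsilon}\le\epsilon,\qquad\sqrt\kappa\in L^p\ \text{ for all }p<2,
\end{equation}
such that the following holds for all $\nu>0$, $u_0\in H$, $f\in L^1_{\loc}([0,\infty);H)$ and $T>0$.
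\begin{enumerate}
\item On every stochastic basis, \eqref{NS} has a unique global solution $u$. It satisfies \eqref{energy} almost surely. If $u'$ is the solution with datum $u_0'$ and the same force, then almost surely
\[\sup_{t\le T}\|u(t)-u'(t)\|\le e^{CR_T^2/\nu^2}\|u_0-u_0'\|.\]
\item For every $q\in[2,\infty)$, almost surely
\begin{equation}\label{serrin}
\int_0^T\|u(t)\|_\infty^q\dd t\le C_q\,\nu^{-1}R_T^q.
\end{equation}
If $f\in L^r_{\loc}([0,\infty);H)$ for some $r>1$, then $u$ is almost surely continuous on $(0,\infty)\times\overline D$ and vanishes on $\partial D$.
\item Let $u^N$ be any Leray--Hopf solution for the smooth noise $\sum_{k\le N}\sigma_kB^k$. Then $u^N\to u$ in law in $L^2(0,T;H)$ as $N\to\infty$.
\item As $\epsilon\to0$, the laws of $u$ are tight in $L^2(0,T;H)$, and every limit is carried by Leray--Hopf solutions of the deterministic equation. If one of these solutions is bounded on $(0,T)\times D$, then $u$ converges to it in probability.
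\end{enumerate}
The constants depend only on the noise and on $q$.
\end{theorem}

The regularization persists as the viscosity vanishes.

\begin{theorem}\label{MT2}
Take the noise of Theorem \ref{MT}, let $u^\nu$ be the solution with viscosity $\nu$, and let $T>0$.
\begin{enumerate}
\item For all data and all $q\in[2,\infty)$, the family $\{u^\nu\}_{\nu>0}$ is bounded in $L^q(\Omega\times(0,T);C(\overline D))$ and converges there as $\nu\to0$. The limit is the unique mild solution of the stochastic Euler equation, in the sense of Definition \ref{defmild}.
\item For $f=0$, there is a non-empty open set of data $u_0\in H\setminus\{0\}$ for which
\[\inf_{\nu>0}\ 2\nu\,\E\int_0^T\|\nabla u^\nu\|^2\dd t\ge\tfrac12\|u_0\|^2.\]
\end{enumerate}
\end{theorem}

The range $p<2$ in \eqref{small} is optimal for \eqref{serrin}.

\begin{prop}\label{sharp}
Let $\{\sigma_k\}\subset\DD$ be any sequence such that $\sqrt\kappa$ is square integrable on some ball in $D$. Let $\nu=1$ and $f=0$. Then there is no constant $K$ such that every $u_0\in H$ with $\|u_0\|=1$ admits a solution with $\E\int_0^1\|u\|_\infty^2\dd t\le K$.
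\end{prop}

Whether transport noise can make the 3D NS equation well posed is a central question in regularization by noise. Galeati \cite{Gal20} showed that high-frequency transport noise acts, in a scaling limit, as an additional viscosity. Flandoli and Luo \cite{FL21} used this to obtain global solutions with high probability on $\mathbb T^3$, for a noise that transports the vorticity. For the energy-conserving noise in \eqref{NS}, Agresti treated first the hyperviscous equation \cite{Agr26a} and then the NS equation itself on $\mathbb T^3$ \cite{Agr26b}, for data in a ball of a subcritical space. Ye \cite{Ye26} reached individual data in $H^{1/2}$. Other types of transport noise are considered in \cite{ABL26,JR26}. Our starting point is the work of Zhao \cite{Zha26}, who introduced a physical boundary and proved that vorticity transport noise delays blow-up in a channel with Navier-slip conditions. That paper singles out infinite lifespan and the no-slip condition as two problems beyond its method.

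In these works the noise is chosen after the size of the datum and the admissible probability of failure, and that probability is positive. Blow-up has been excluded with probability one for noises that are superlinear functions of the solution \cite{BMX23,Bag23}. Such noises are not of transport type and do not respect \eqref{energy}.

In Theorem \ref{MT}, one linear transport noise works with probability one for all data, forces and viscosities, for all time, and with no-slip walls. We know of no earlier result of this kind, even without a boundary. The noise is indispensable: without it, uniqueness fails for some forces in $L^1_tL^2_x$ \cite{ABC22,ABC23}, and \eqref{serrin} fails by Proposition \ref{sharp}.

\subsection{The scheme of the proof}
An additional constant viscosity, however large, controls only a bounded set of data. We use the corrector to impose constraints instead. There are three steps.

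First, given a finite-dimensional space $E\subset\DD$, we build a finite family of fields whose corrector vanishes on a small perturbation of $E$ and is very large in the remaining directions. Fields in a thin tube can force the velocity to be constant along the tube, which then acts as a rigid wire. If they are tangent to the cross-sections of a straight tube, then by incompressibility they force only the axial component to be constant, and the tube acts as a sliding joint. Wires and joints can be assembled into a linkage that imposes any translation-invariant linear relation among the velocities at finitely many points. Curves have zero capacity in $\R^3$, so a velocity field obeying the relations can be fitted to the linkage at almost no cost.

Second, we iterate, adding one dimension to $E$ each time. Each new basis vector carries a ripple of tiny amplitude and huge gradient, placed away from the noise already built. In the limit, $\V$ is a closed subspace of $V$, dense in $H$, on which
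\begin{equation}\label{GN}
\|v\|_\infty\le C_\theta\|v\|^{1-\theta}\|\nabla v\|^\theta\qquad\text{for every }\theta\in(0,1].
\end{equation}
On this space the ordinary energy estimate is subcritical. The ripples also ensure that the viscous form dominates the corrector, which leads to equality in \eqref{energy}.

Third, we show that the dynamics enforces the constraints. Leray--Hopf solutions for the truncated noise satisfy no uniform bound beyond the energy inequality, yet their limits lie in $L^2_t\V$.

Several ideas are borrowed. Nonlocal effects of thin, highly conducting fibres are well known in homogenization; see \cite{BB98}. Camar-Eddine and Seppecher \cite{CS03} showed that high-contrast elastic composites realize essentially every nonnegative objective quadratic energy, and their theorem suggested Proposition \ref{gen}. The ring in Lemma \ref{link} is the funicular polygon of graphic statics. The third step adapts the argument of \cite{Gal20,FGL22}, in which a small noise covariance makes the martingale term negligible.

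\subsection{Further comments}
The noise is specially designed. It is neither homogeneous nor isotropic, and by Proposition \ref{sharp} it is not square integrable on any ball. We obtain continuous velocities and do not claim that they are smooth. Thus Theorem \ref{MT} does not contain the results of \cite{Agr26b,Ye26,Zha26}, where the noise is smooth, and it leaves open almost sure regularity for a smooth noise.

The space $\V$ does not contain $\DD$, so the test functions in \eqref{weak} depend on the noise. Part 3 of Theorem \ref{MT} shows that this is the correct meaning of \eqref{NS}: it is what the classical weak formulation gives when the series defining $W$ is summed, with no counterterm. Part 4 shows that the noise has a small effect on a deterministic solution for as long as that solution stays bounded. Our constants are not uniform in $\epsilon$, so nothing follows about deterministic regularity.

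\subsection*{Organization of the paper}
Sections \ref{sec2}, \ref{sec3} and \ref{sec4} carry out the three steps above. Section \ref{sec5} contains the estimates uniform in $\nu$, and Section \ref{sec6} assembles the two theorems. The appendices prove a capacity lemma and Proposition \ref{sharp}.

\subsection*{Notation}
\begin{itemize}
\item $\|\cdot\|_p$ is the norm of $L^p(D)$, and $\la\cdot,\cdot\ra$ is the $L^2$ pairing. We write $\partial_a:=a\cdot\nabla$.
\item $X$ is the completion of $\DD$ for $\|v\|_X:=\|v\|+\|\nabla v\|+\|v\|_\infty$. Its elements lie in $V$, are continuous on $\overline D$ and vanish on $\partial D$.
\item For $\sigma\in\DD$, $L_\sigma:=\mathrm P(\sigma\cdot\nabla)$. For a finite family $\Sigma$ in $\DD$, repetitions being allowed,
\[[v]_\Sigma^2:=\sum_{\sigma\in\Sigma}\|L_\sigma v\|^2,\qquad\kappa_\Sigma:=\sum_{\sigma\in\Sigma}|\sigma|^2,\qquad\supp\Sigma:=\bigcup_{\sigma\in\Sigma}\supp\sigma.\]
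\end{itemize}

\section{Finite-dimensional constraints generated by transport fields}\label{sec2}
This section is deterministic. It produces one generation of the noise.

\begin{prop}\label{gen}
Let $E\subset\DD$ be a finite-dimensional subspace, $\delta>0$ and $p\in[1,2)$. There are a finite family $\Sigma$ in $\DD$ and a linear map $\TT:E\to\DD$ such that, for all $e\in E$ and $v,w\in V$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $[\TT e]_\Sigma=0$ and $\|\TT e-e\|_X\le\delta\|e\|$;
\item $\dist_H(v,E)\le\delta(\|\nabla v\|+[v]_\Sigma)$;
\item $\sum_{\sigma\in\Sigma}\la L_\sigma v,w\ra^2\le\delta^2\|\nabla v\|^2\|\nabla w\|^2$;
\item $|\supp\Sigma|\le\delta$ and $\|\sqrt{\kappa_\Sigma}\|_p\le\delta$.
\end{enumerate}
\end{prop}

\subsection{Oscillating fields and linkages}
The first lemma lets the corrector control a prescribed local average of $\nabla v$, despite the projection $\mathrm P$.

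\begin{lemma}\label{osc}
Let $U\subset D$ be open, $m\in C_c^\infty(U)$ and $\gamma,\eta>0$. Let $a,b,k$ be unit vectors with $k\perp a$ and $k\perp b$. There is a finite family $\Sigma$ in $\DD$, supported in $U$ and pointwise orthogonal to $a\times k$, such that for all $v,w\in V$
\[\Big|\int m\,b\cdot\partial_av\dd x\Big|\le\gamma[v]_\Sigma+\eta\|\nabla v\|,\qquad\int\kappa_\Sigma\dd x\le17\gamma^{-2}\|m\|_1^2,\]
and $\sum_{\sigma\in\Sigma}\la L_\sigma v,w\ra^2\le\eta^2\|\nabla v\|^2\|\nabla w\|^2$.
\end{lemma}
\begin{proof}
We may assume $m\not\equiv0$. Take $\zeta\in C_c^\infty(U)$ equal to $1$ on $\supp m$, and set $\chi=\zeta(m^2+t^2)^{1/4}$, $\chi'=m(m^2+t^2)^{-1/4}$. Then $m=\chi\chi'$, and $\|\chi\|\|\chi'\|\le2\|m\|_1$ for small $t>0$. After multiplying $\chi$ and $\chi'$ by reciprocal constants, $\|\chi'\|=\gamma/2$ and $\|\chi\|\le4\|m\|_1/\gamma$. For integers $M<j\le2M$, let
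\[\sigma_j:=\sqrt{\tfrac2M}\,j^{-1}\curl\big(\chi\sin(jk\cdot x)\,a\times k\big)=\sqrt{\tfrac2M}\,\big(\chi\cos(jk\cdot x)\,a+O(M^{-1})\big).\]
These fields belong to $\DD$ and are orthogonal to $a\times k$. Define $\psi_j\in\DD$ by the same formula with $(\chi',b)$ in place of $(\chi,a)$.

The averages $M^{-1}\sum_j\cos(js)$ are bounded by $1$ and tend to $0$ for $s\notin2\pi\mathbb Z$. By dominated convergence, as $M\to\infty$,
\[\sum_j\psi_j\otimes\sigma_j\to m\,b\otimes a\ \text{ in }L^2,\qquad\sum_j\|\sigma_j\|^2\to\|\chi\|^2,\qquad\sum_j\|\psi_j\|^2\to\gamma^2/4,\]
and $Q(x,y):=\sum_j\sigma_j(x)\otimes\sigma_j(y)\to0$ in $L^3(D\times D)$. Take $\Sigma=\{\sigma_j\}$ with $M$ large. The bound on $\int\kappa_\Sigma$ is then clear. Since $\psi_j\in H$,
\[\Big|\sum_j\int\psi_j\cdot(\sigma_j\cdot\nabla)v\dd x\Big|=\Big|\sum_j\la L_{\sigma_j}v,\psi_j\ra\Big|\le\gamma[v]_\Sigma,\]
which gives the first inequality. Finally, $\sum_j\la L_{\sigma_j}v,w\ra^2\le\|Q\|_{L^3}\big\||\nabla v||w|\big\|_{3/2}^2$, and the last inequality follows from $V\subset L^6$.
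\end{proof}

The second lemma is linear algebra. Let $I$ be the vertex set of a finite connected graph. For $c\in(\R^3)^I$, let $\osc c$ be the maximum of $|c_i-c_j|$ over adjacent $i,j$. A \emph{linkage} over $I$ consists of
\begin{itemize}
\item a finite set $\mathsf A\supset I$ of \emph{bodies}, and a map $\pi:\mathsf A\to I$ equal to the identity on $I$;
\item finitely many \emph{joints} $(\alpha,\beta,n)$, where $\alpha\ne\beta$ are bodies, $\pi(\alpha)$ and $\pi(\beta)$ are equal or adjacent, and $n\in\R^3\setminus\{0\}$.
\end{itemize}
A \emph{motion} is a vector $z\in(\R^3)^{\mathsf A}$ with $(z_\alpha-z_\beta)\cdot n=0$ for every joint.

\begin{lemma}\label{link}
Let $\EE\subset(\R^3)^I$ be a subspace containing the constant configurations. There is a linkage such that every motion satisfies $z|_I\in\EE$, and every $c\in\EE$ extends to a motion with $|z_\alpha-c_{\pi(\alpha)}|\le C_0\osc c$ for all $\alpha$. The constant $C_0$ is absolute.
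\end{lemma}
\begin{proof}
\step{I} Linkages can be superposed, sharing only the bodies in $I$. So we may assume that $\EE$ is a hyperplane. Take a walk $i_0,\dots,i_M$ through all the vertices. A functional that vanishes on constants depends only on the increments along the walk. Hence $\EE$ has an equation
\[\sum_{k=1}^M\beta_k\cdot(c_{i_k}-c_{i_{k-1}})=0,\qquad\beta_k\in\R^3,\quad\sum_k|\beta_k|\le\tfrac1{10}.\]
Fix orthonormal vectors $\xi,\xi'$. Add bodies with velocities $a_0,\dots,a_M$ over $i_0,\dots,i_M$, and put $y_k:=\xi\cdot(a_k-c_{i_k})$. We shall impose
\begin{equation}\label{signal}
y_0=y_M=0,\qquad y_k-y_{k-1}=\beta_k\cdot(c_{i_k}-c_{i_{k-1}})\quad(1\le k\le M).
\end{equation}
These relations imply $c\in\EE$. Conversely, if $c\in\EE$, they determine numbers $y_k$ with $|y_k|\le\osc c$, and we take $a_k=c_{i_k}+y_k\xi$. The conditions $y_0=0$ and $y_M=0$ are joints.

\step{II} For fixed $k$, the last relation in \eqref{signal} reads $\sum_{l=1}^4b_l\cdot w_l=0$, where
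\[(w_l)=(a_k,\ c_{i_k},\ a_{k-1},\ c_{i_{k-1}}),\qquad(b_l)=(\xi,\ -\xi-\beta_k,\ -\xi,\ \xi+\beta_k).\]
Put $s_0=\xi'$ and $s_l=s_{l-1}+b_l$. Then $s_4=s_0$, $|s_l|\le2$ and $|s_{l-1}\times s_l|\ge\frac12$. Add four bodies over $i_k$, with velocities $q_1,\dots,q_4$ and $q_0:=q_4$, and the joints
\[(q_l-w_l)\cdot b_l=0,\qquad(q_l-q_{l-1})\cdot s_{l-1}=0\qquad(1\le l\le4).\]
They imply $\sum_lb_l\cdot w_l=\sum_l(s_l-s_{l-1})\cdot q_l=\sum_ls_{l-1}\cdot(q_{l-1}-q_l)=0$.

Conversely, let $c\in\EE$, with the $a_k$ of Step I. All relations are invariant under a common translation, so we may assume $c_{i_k}=0$. Then $|w_l|\le2\osc c$. Put $t_l=\sum_{j\le l}b_j\cdot w_j$, so that $t_0=t_4=0$. Let $q_l$ be the solution of least norm of
\[q_l\cdot s_{l-1}=t_{l-1},\qquad q_l\cdot s_l=t_l.\]
The eight joint relations hold, and $|q_l|\le C_0\osc c$.
\end{proof}

The third lemma is a solenoidal form of the fact that curves have zero capacity. It is proved in Appendix \ref{appA}.

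\begin{lemma}\label{thin}
Let $\Gamma\subset D$ be a finite union of closed segments and let $Z$ be compact. Let $\psi$ be smooth and divergence-free near $\Gamma$, and zero near $\Gamma\cap Z$. For every $\eta>0$ there is $\phi\in\DD$ with $\phi=\psi$ near $\Gamma$, $\phi=0$ near $Z$, and
\[\|\nabla\phi\|\le\eta,\qquad\|\phi\|_\infty\le3\max_\Gamma|\psi|+\eta.\]
\end{lemma}

We also use the classical formula for a divergence-free field $\psi$ on a ball centred at $x_0$:
\begin{equation}\label{potential}
\psi=\curl A,\qquad A(x)=\int_0^1s\,\psi(x_0+s(x-x_0))\times(x-x_0)\dd s.
\end{equation}

\subsection{Proof of Proposition \ref{gen}}
The construction depends on a small $h\in(0,\frac1{10})$. Constants $C$ may depend on $D$, $E$ and $p$, but not on $h$. Constants $C_h$ may also depend on $h$ and on the objects chosen in Step I.

\step{I} We place a linkage in $D$. Consider the closed cubes of the grid $h\mathbb Z^3$ contained in $D$, two of them being adjacent if they share a face. Let $\{Q_i\}_{i\in I}$ be the connected component of a cube containing a fixed point of $D$, and let $D_h$ be its union. Since $D$ is connected, each compact subset of $D$ lies in $D_h$ for small $h$. Thus $|D\setminus D_h|\to0$. Let $x_i$ be the centre of $Q_i$ and $Z_i:=\overline B(x_i,h^2)$. Apply Lemma \ref{link} to
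\[\EE:=\{(e(x_i)+c)_{i\in I}\mid e\in E,\ c\in\R^3\},\]
and normalize the directions of the joints to be unit vectors.

For each body $\alpha\notin I$, pick a point $x_\alpha$ in the interior of $Q_{\pi(\alpha)}$. For each joint $(\alpha,\beta,n)$, pick a segment with direction $n$ in the interior of $Q_{\pi(\alpha)}$, and assign its first endpoint to $\alpha$ and its second to $\beta$. We take these points and segments disjoint from each other and from the $Z_i$.

For each joint, connect $x_\alpha$ and $x_\beta$ to their endpoints by polygonal paths in the interior of the box $Q_{\pi(\alpha)}\cup Q_{\pi(\beta)}$. Let $K_\alpha$ be the union of $\{x_\alpha\}$, the paths issued from it, and $Z_\alpha$ if $\alpha\in I$. An open box stays connected when finitely many disjoint closed balls inside it and finitely many segments are removed. Drawing the paths one at a time, we can therefore arrange that the $K_\alpha$ are pairwise disjoint, and that $K_\alpha$ meets the joint segments only at the endpoints assigned to $\alpha$. Note that $K_\alpha\subset B(x_{\pi(\alpha)},2h)$. Let $\Gamma$ be the union of all paths and joint segments.

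\step{II} We define $\TT$ on a fixed basis of $E$ and extend it linearly. Let $e$ be a basis vector. Let $A_i$ be the potential \eqref{potential} of $e-e(x_i)$ centred at $x_i$. Let $\zeta_i$ be a standard cut-off equal to $1$ on $B(x_i,2h^2)$ and supported in $B(x_i,3h^2)$. The field
\[e':=e-\sum_i\curl(\zeta_iA_i)\]
equals $e(x_i)$ near $Z_i$. The difference $e'-e$ is $O(h^2)$, has bounded gradient, and is supported on a set of measure $O(h^3)$. Hence $\|e'-e\|_X\le Ch^{3/2}$.

Extend $(e(x_i))_i$ to a motion $z$ with $|z_\alpha-e(x_{\pi(\alpha)})|\le Ch$. Set $\Psi:=z_\alpha$ near $K_\alpha$. Near the segment of a joint $(\alpha,\beta,n)$, set
\[\Psi(x):=z_\alpha+\vartheta(x\cdot n)(z_\beta-z_\alpha),\]
where $\vartheta$ is smooth, takes values in $[0,1]$, and equals $0$ near the first endpoint and $1$ near the second. These definitions are consistent on small enough neighbourhoods, and $\dive\Psi=0$ because $(z_\beta-z_\alpha)\cdot n=0$. Moreover, $\Psi-e'$ is $O(h)$ on $\Gamma$ and vanishes near $Z:=\bigcup_iZ_i$. Apply Lemma \ref{thin} to $\Psi-e'$ with $\eta=h$, and put $\TT e:=e'+\phi$. By linearity,
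\begin{equation}\label{Te}
\|\TT e-e\|_X\le Ch\|e\|\qquad(e\in E).
\end{equation}
There is $\rho_0\in(0,h^2)$, less than $\dist(\Gamma,\partial D)$, such that every $\TT e$ is constant on the $\rho_0$-neighbourhood of each $K_\alpha$, and is a function of $x\cdot n$ on the $\rho_0$-neighbourhood of each joint segment.

\step{III} We put noise along $\Gamma$. Let $\omega\in C_c^\infty(B(0,1))$ be a radial mollifier, $\omega_s:=s^{-3}\omega(\cdot/s)$ and $v_s:=v*\omega_s$. Let $\rho<\rho_0$ and $\gamma>0$ be chosen below. For a segment $[x,x']\subset\Gamma$ with unit direction $a$,
\[v_\rho(x')-v_\rho(x)=\int m\,\partial_av,\qquad m:=\int_{[x,x']}\omega_\rho(\cdot-y)\dd\ell(y).\]
Here $m$ is supported in the open $\rho$-neighbourhood $U$ of the segment, and $\|m\|_1=|x'-x|$.

For a segment of a path, apply Lemma \ref{osc} three times, with $b$ ranging over an orthonormal basis. For a joint segment, complete $n$ to an orthonormal basis $n,\tau_1,\tau_2$. Since $\dive v=0$,
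\[n\cdot\partial_nv=-\tau_1\cdot\partial_{\tau_1}v-\tau_2\cdot\partial_{\tau_2}v.\]
Apply Lemma \ref{osc} with $(a,b,k)=(\tau_1,\tau_1,\tau_2)$ and $(\tau_2,\tau_2,\tau_1)$. The resulting fields are orthogonal to $n$. In all cases we use the parameter $\gamma$ and some $\eta\le\gamma$. Let $\Sigma'$ be the union of these families. By Step II, $(\sigma\cdot\nabla)\TT e=0$ for $\sigma\in\Sigma'$.

Let $v\in V$ and $z_\alpha:=v_\rho(x_\alpha)$. Summing along the paths, we get for every joint
\[|(z_\alpha-z_\beta)\cdot n|\le C_h\gamma(\|\nabla v\|+[v]_{\Sigma'}).\]
The linear map $z\mapsto z|_I\bmod\EE$ vanishes on motions. Hence $\dist(z|_I,\EE)$ is at most $C_h$ times the largest of these quantities. The constants do not depend on $\rho$. We can thus fix $\gamma$, independently of $\rho$, so that for each $v\in V$ there are $e\in E$ and $c\in\R^3$ with
\begin{equation}\label{sample}
\max_i|v_\rho(x_i)-e(x_i)-c|\le h(\|\nabla v\|+[v]_{\Sigma'}).
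\end{equation}
Now $\int\kappa_{\Sigma'}\le C_h$ and $|\supp\Sigma'|\le C_h\rho^2$. By H\"older's inequality, $\|\sqrt{\kappa_{\Sigma'}}\|_p\le C_h\rho^{2/p-1}$. As $p<2$, we can fix $\rho$ so that this norm and $|\supp\Sigma'|$ are both at most $h$.

\step{IV} We put noise in the balls $Z_i$, to couple the linkage to the surrounding fluid. Let $r=h^2$. Differentiating $v_s(x_i)$ in $s$ gives
\[v_r(x_i)-v_\rho(x_i)=\sum_{l=1}^3\int m_{i,l}\,\partial_lv,\qquad m_{i,l}(x):=\int_\rho^r\omega_s(x-x_i)\frac{(x-x_i)_l}{s}\dd s.\]
The function $m_{i,l}$ is smooth, is supported in the interior of $Z_i$, and has $\|m_{i,l}\|_1\le r$. Apply Lemma \ref{osc} to each of the nine scalar terms, with $1$ in place of $\gamma$ and with $\eta\le h$. This gives a family $\Sigma_i$ supported in $Z_i$ such that
\begin{equation}\label{contact}
|v_r(x_i)-v_\rho(x_i)|\le C([v]_{\Sigma_i}+h\|\nabla v\|),\qquad\int\kappa_{\Sigma_i}\le Ch^4.
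\end{equation}
Let $\Sigma$ be the union of $\Sigma'$ and the $\Sigma_i$. Since $\TT e$ is constant on $Z_i$, \eqref{Te} gives (i) for small $h$. Since $\#I\le Ch^{-3}$, we have $\sum_i\int\kappa_{\Sigma_i}\le Ch$ and $|Z|\le Ch^3$, which gives (iv). Property (iii) holds if the parameters $\eta$ in the finitely many uses of Lemma \ref{osc} are small enough.

\step{V} It remains to prove (ii). Normalize $\|\nabla v\|+[v]_\Sigma=1$, and let $\bar v_i$ be the mean of $v$ on $Q_i$. The Poincar\'e and Sobolev inequalities give $\|v-\bar v_i\|_{L^2(Q_i)}\le Ch\|\nabla v\|_{L^2(Q_i)}$ and
\[|v_r(x_i)-\bar v_i|\le\|\omega_r\|_{6/5}\|v-\bar v_i\|_{L^6(Q_i)}\le Ch^{-1}\|\nabla v\|_{L^2(Q_i)}.\]
Hence $\sum_i\|v-v_r(x_i)\|^2_{L^2(Q_i)}\le Ch$. By \eqref{contact}, $\sum_ih^3|v_r(x_i)-v_\rho(x_i)|^2\le Ch^2$. Take $e,c$ from \eqref{sample}. All norms on $E+\R^3$ are equivalent, so
\begin{align*}
\|v-e-c\|_{L^2(D_h)}&\le Ch^{1/2}+Ch\|e+c\|,\\
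\|v-e-c\|_{L^2(D\setminus D_h)}&\le|D\setminus D_h|^{1/3}\|v-e-c\|_6\le C|D\setminus D_h|^{1/3}(1+\|e+c\|).
\end{align*}
Since $\|e+c\|\le C+\|v-e-c\|$, we get $\|v-e-c\|\le\delta$ for small $h$, uniformly in $v$. Constant fields are orthogonal to $H$, so $\|v-e\|\le\|v-e-c\|\le\delta$. \qed

\section{Construction of the noise and of its energy space}\label{sec3}
We now iterate Proposition \ref{gen} and determine the resulting space $\V$.

\subsection{The iteration}
Fix an orthonormal basis $\{g_i\}_{i\ge1}\subset\DD$ of $H$, independent of $\epsilon$, whose span is dense in $V$. Let $n_0:=\lceil1/\epsilon\rceil$. Generations are indexed by $n\ge n_0$. At stage $n$ we have fields $e^n_1,\dots,e^n_n\in\DD$, starting from $e^{n_0}_i:=g_i$. Let $E_n$ be their span, and let $\Pi_n:V\to E_n$ be the projection orthogonal for $\la\nabla\cdot,\nabla\cdot\ra$. Since $E_n\subset\DD$, an integration by parts extends $\Pi_n$ to a bounded operator on $H$. We make three choices, in this order.

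\begin{enumerate}[label=(\alph*)]
\item Choose $M_n\ge100(1+|D|)n/\epsilon$ larger than each of
\[\|I-\Pi_n\|_{\LL(H)},\qquad\|e^n_i\|_X\ (i\le n),\qquad\|g_i\|_X\ (i\le n+1),\qquad\Lambda_l,\ \delta_l^{-1}\ (n_0\le l<n),\]
and put $\delta_n:=e^{-M_n}$.
\item Apply Proposition \ref{gen} to $E_n$, $\delta_n$ and $p=2-1/n$, obtaining $\Sigma_n$ and $\TT_n$. Write $[\cdot]_n:=[\cdot]_{\Sigma_n}$, and choose $\Lambda_n\ge1$ with $[v]_n\le\Lambda_n\|\nabla v\|$ on $V$. Put $e^{n+1}_i:=\TT_ne^n_i$ for $i\le n$.
\item Put $e^{n+1}_{n+1}:=g_{n+1}+d_{n+1}$. Here $d_{n+1}\in\DD$ is supported away from the compact set $\bigcup_{l\le n}\supp\Sigma_l$, satisfies $\|d_{n+1}\|+\|d_{n+1}\|_\infty\le\delta_n$, and is such that
\begin{equation}\label{mu}
\mu_{n+1}:=\|\nabla e^{n+1}_{n+1}\|\ge\delta_n^{-1}\Big(\sum_{l\le n}\Lambda_l^2+\max_{i\le n}\|\Delta e^{n+1}_i\|\Big).
\end{equation}
One can take $d_{n+1}=t^{-3/2}\curl(0,0,\chi\sin tx_1)$, with a suitable cut-off $\chi$ and $t$ large.
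\end{enumerate}

The sequence $\{\sigma_k\}$ lists $\Sigma_{n_0},\Sigma_{n_0+1},\dots$ in order, so that $[v]^2=\sum_n[v]_n^2$. By (a),
\begin{equation}\label{delta}
\sum_{l\ge n}\delta_l\le2\delta_n,\qquad n\delta_n\le\frac{\epsilon}{100(1+|D|)},\qquad4M_{n+1}^2\delta_{n+1}\le\delta_n.
\end{equation}
Property (iv), the triangle inequality and H\"older's inequality now give \eqref{small}.

By (i) and induction, $\|e^n_i\|\le2$ and $\|e^{n+1}_i-e^n_i\|_X\le2\delta_n$. Hence $e^n_i$ converges in $X$ to some $e_i$, and
\begin{equation}\label{close}
\|e_i-e^n_i\|_X\le4\delta_n\ \ (i\le n),\qquad\sum_{i\le n}\|e^n_i-g_i\|\le(4n_0+10)\delta_{n_0}\le\tfrac12.
\end{equation}
Thus $\sum_i\|e_i-g_i\|\le\frac12$, and $\{e_i\}$ is a Riesz basis of $H$. Every $v\in H$ has a unique expansion $v=\sum_ic_ie_i$, with $\|v\|^2\sim\sum_ic_i^2$. The linear map $J_n$ defined on $E_n$ by $J_ne_i^n:=e_i$ satisfies
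\begin{equation}\label{Jn}
\|J_ne-e\|_X\le8\sqrt n\,\delta_n\|e\|.
\end{equation}

By construction, $[e^{n+1}_i]_n=0$ for $i\le n$, and $[e^i_i-g_i]_n=0$ for $i>n$. Together with \eqref{delta} and \eqref{close}, this yields
\begin{equation}\label{noisebasis}
\Lambda_n[e_i]_n\le\delta_n\quad(i\le n),\qquad\Lambda_n[e_i-g_i]_n\le\delta_{i-1}\quad(i>n).
\end{equation}

For $i>n_0$, put $\lambda_i:=[g_i]_{i-1}$ and $m_i:=M_{i-1}$. For $i\le n_0$, put $\lambda_i=\mu_i:=1$ and $m_i:=M_{n_0}$. By \eqref{close}, $\dist_H(g_{n+1},E_n)\ge\frac12$. Property (ii) then gives $\frac12\le\delta_n(M_n+\lambda_{n+1})$, so $\lambda_i\ge\frac14e^{m_i}$ for $i>n_0$. In particular,
\begin{equation}\label{lacunary}
\sum_im_i^{r}\lambda_i^{-\theta}<\infty\qquad\text{for all }r,\theta>0.
\end{equation}
Finally, (a), \eqref{close} and \eqref{noisebasis} give
\begin{equation}\label{lowmode}
\|e_i\|_\infty\le2m_i,\qquad\text{and}\qquad\|\nabla e_j\|\le2m_i,\quad[e_j]\le Cm_i^3\quad\text{for }j<i.
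\end{equation}
For the last bound we used $[e_j]\le\sum_{n<j}\Lambda_n\|\nabla e_j\|+\sum_{n\ge j}\delta_n$.

\subsection{The energy space}
For $s\in(0,1]$, let $\HH_s$ be the space of $v=\sum_ic_ie_i$ with $|v|_s^2:=\sum_i\lambda_i^{2s}c_i^2<\infty$. Its dual $\HH_{-s}$ with respect to the $L^2$ pairing has norm $|F|_{-s}^2=\sum_i\lambda_i^{-2s}\la F,e_i\ra^2$. Put $\HH_0:=H$. Since $\lambda_i\to\infty$, the embeddings in this scale are compact. From now on, constants may depend on the noise.

\begin{prop}\label{space}
The space $\V$ is the closure in $V$ of the span of $\{e_i\}$. In particular it is dense in $H$. For $v\in\V$,
\begin{equation}\label{dominate}
[v]\le\sum_n\Lambda_n[v]_n\le C\|\nabla v\|,\qquad\|v\|^2+[v]^2\sim|v|_1^2.
\end{equation}
For every $\theta\in(0,1]$, $u\in H$ and $v\in\V$, with $\NN(u,v):=\mathrm P(u\cdot\nabla)v$,
\begin{equation}\label{zero}
\|v\|_\infty\le C_\theta|v|_\theta,\qquad|\NN(u,v)|_{-\theta}\le C_\theta\|u\||v|_\theta,\qquad\sum_k|L_kv|_{-\theta}^2\le C_\theta|v|_\theta^2.
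\end{equation}
Consequently \eqref{GN} holds on $\V$.
\end{prop}
\begin{proof}
We use the following fact twice. Suppose that the Gram matrix of a sequence $\{y_i\}$ in a Hilbert space differs from the identity by a compact operator, and that the map $a\mapsto\sum_ia_iy_i$ is injective on $\ell^2$. Then $\|\sum_ia_iy_i\|\sim\|a\|_{\ell^2}$, by the Fredholm alternative. In both applications, injectivity holds because $\{e_i\}$ is a Riesz basis of $H$. Let $\mathcal W$ be the closed span of $\{e_i\}$ in $V$.

\step{I} We show $\mathcal W\subset\V$. Let $i>n_0$ and $j<i$. By \eqref{mu},
\[|\la\nabla e^i_j,\nabla e^i_i\ra|\le2\|\Delta e^i_j\|\le2\delta_{i-1}\mu_i.\]
With \eqref{close}, this gives $|\la\nabla e_j,\nabla e_i\ra|\le C\delta_{i-1}\mu_i\mu_j$. Also $\|\nabla e_i\|=\mu_i+O(\delta_i)$. So the Gram matrix of $\{e_i/\mu_i\}$ in $V$ is a Hilbert--Schmidt perturbation of the identity, and $\|\nabla v\|^2\sim\sum_i\mu_i^2c_i^2$ on $\mathcal W$. By \eqref{noisebasis} and \eqref{mu}, for $i>n_0$,
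\[\sum_n\Lambda_n[e_i]_n\le\sum_{n<i}\Lambda_n^2\|\nabla g_i\|+i\delta_{i-1}+2\delta_i\le Cm_i\delta_{i-1}\mu_i.\]
For $i\le n_0$ the left side is at most $2\delta_{n_0}$. Since $\sum_{i>n_0}m_i\delta_{i-1}<\infty$ and $\mu_i|c_i|\le C\|\nabla v\|$, the first part of \eqref{dominate} holds on $\mathcal W$. Hence $\mathcal W\subset\V$.

\step{II} Conversely, let $v\in\V$. By (ii),
\[\|v-\Pi_nv\|\le M_n\dist_H(v,E_n)\le M_n\delta_n(\|\nabla v\|+[v])\to0,\]
while $\|\nabla\Pi_nv\|\le\|\nabla v\|$. By \eqref{Jn}, the fields $J_n\Pi_nv\in\mathcal W$ converge weakly to $v$ in $V$. So $v\in\mathcal W$.

\step{III} Let $y_i:=\lambda_i^{-1}(e_i,\{L_ke_i\}_k)\in H\oplus\ell^2(H)$. For $i>n_0$, let $\bar y_i$ have the entries $\lambda_i^{-1}L_kg_i$ at the indices $k$ of generation $i-1$, and zero elsewhere. The $\bar y_i$ are orthonormal. By \eqref{noisebasis},
\[\lambda_i\|y_i-\bar y_i\|\le2+\sum_{n<i-1}\Lambda_n\|\nabla g_i\|+i\delta_{i-1}+2\delta_i\le Cm_i^3.\]
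By \eqref{lacunary}, $\sum_i\|y_i-\bar y_i\|^2<\infty$. This proves the second part of \eqref{dominate} for finite sums, and hence on $\V$.

\step{IV} By \eqref{lacunary} and the Cauchy--Schwarz inequality, $\sum_im_i^3|c_i|\le C_\theta|v|_\theta$. The first bound in \eqref{zero} then follows from \eqref{lowmode}. The quantities $\la(u\cdot\nabla)e_j,e_i\ra$ and $\la L_ke_j,e_i\ra$ are antisymmetric in $(i,j)$. They vanish for $i=j$, and otherwise we may put the derivative on the smaller index. So \eqref{lowmode} gives, for all $i,j$,
\[|\la(u\cdot\nabla)e_j,e_i\ra|\le Cm_i^2m_j^2\|u\|,\qquad\Big(\sum_k\la L_ke_j,e_i\ra^2\Big)^{1/2}\le Cm_i^3m_j^3.\]
Multiply by $|c_j|$ and sum over $j$. Then square, multiply by $\lambda_i^{-2\theta}$ and sum over $i$. This proves the other two bounds. Finally, H\"older's inequality and \eqref{dominate} give
\begin{equation}\label{interp}
|v|_\theta\le C\|v\|^{1-\theta}|v|_1^\theta\le C\|v\|^{1-\theta}\|\nabla v\|^\theta,
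\end{equation}
and \eqref{GN} follows.
\end{proof}

By density, the bounds \eqref{zero} extend to $v\in\HH_\theta$. Elements of $\HH_\theta$ are continuous on $\overline D$ and vanish on $\partial D$.

\section{Limit of the Navier--Stokes equation with truncated noise}\label{sec4}
In this section $\nu>0$, $u_0$, $f$ and $T$ are fixed, and $R:=R_T$. The energy inequality implies
\begin{equation}\label{apriori}
\sup_{t\le T}\|u(t)\|\le R,\qquad2\nu\int_0^T\|\nabla u\|^2\dd t\le R^2\qquad\text{almost surely}.
\end{equation}

\subsection{Energy equality and pathwise uniqueness}
\begin{prop}\label{unique}
Let $u$ be adapted, weakly continuous in $H$, with paths in $L^2(0,T;\V)$, and suppose that \eqref{weak} holds on $[0,T]$. Then $u\in C([0,T];H)$, and \eqref{energy} and \eqref{serrin} hold almost surely. Two such processes on the same stochastic basis satisfy the stability estimate of Theorem \ref{MT}.
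\end{prop}
\begin{proof}
By \eqref{GN}, $|\la(u\cdot\nabla)u,\varphi\ra|\le C\|u\|\|\nabla u\|\|\nabla\varphi\|$ for $\varphi\in\V$. So the drift lies in $L^2(0,T;\V^*)+L^1(0,T;H)$, and $\{L_ku\}_k$ lies in $L^2(0,T;\ell^2(H))$. The It\^o formula for $\|u\|^2$ in the triple $\V\subset H\subset\V^*$ therefore applies, and it gives strong continuity; see \cite{GS17}. The martingale term vanishes because $\la L_ku,u\ra=0$, and the quadratic variation $[u]^2$ cancels the corrector. This proves \eqref{energy}. Then \eqref{serrin} follows from \eqref{apriori} and \eqref{GN} with $\theta=2/q$.

The same cancellations occur for $w=u-u'$. Hence
\[\frac{\mathrm d}{\mathrm dt}\|w\|^2+2\nu\|\nabla w\|^2=2\la(w\cdot\nabla)w,u\ra\le2\nu\|\nabla w\|^2+\frac1{2\nu}\|u\|_\infty^2\|w\|^2.\]
We conclude by the Gronwall inequality and \eqref{serrin} with $q=2$.
\end{proof}

\subsection{Convergence of the Leray--Hopf solutions}
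Let $u^N$ be any Leray--Hopf solution for $\sigma_1,\dots,\sigma_N$. In this subsection, constants may depend on $\nu,R,T$, but not on $N$. Let $H_w$ be the closed ball of radius $R$ in $H$ with the weak topology. The space $\mathcal Z:=L^2(0,T;H)\cap C([0,T];H_w)$ is Polish.

\begin{prop}\label{conv}
The laws of $u^N$ are tight in $\mathcal Z$. Every limit is the law of a solution of \eqref{NS} on $[0,T]$, defined on some stochastic basis.
\end{prop}

The essential point is that $u^N$ approaches $\V$.

\begin{lemma}\label{enforce}
For large $N$ there are $\V$-valued processes $v^N$ such that $\|\nabla v^N\|\le2\|\nabla u^N\|$ and $\E\int_0^T\|u^N-v^N\|\dd t\to0$.
\end{lemma}
\begin{proof}
\step{I} Write $u=u^N$, and let $n=n(N)$ be the last generation entirely contained in $\sigma_1,\dots,\sigma_N$. Call an index $k\le N$ \emph{new} if it belongs to generation $n$ or $n+1$, and \emph{old} otherwise. Let $\A$ be the positive self-adjoint operator in $H$ with form domain $V$ and
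\[\|\A^{1/2}v\|^2=\|\nabla v\|^2+\frac12\sum_{k\text{ new}}\|L_kv\|^2.\]
The equation reads $\mathrm du=(-\A u+F)\dd t+\sum_{k\le N}L_ku\dd B^k$, where
\[\la F,\varphi\ra=(1-\nu)\la\nabla u,\nabla\varphi\ra-\frac12\sum_{k\text{ old}}\la L_ku,L_k\varphi\ra-\la(u\cdot\nabla)u,\varphi\ra+\la f,\varphi\ra.\]
We have $\sum_{k\text{ old}}\|L_kv\|^2\le M_n^3\|\nabla v\|^2$ and $\|(u\cdot\nabla)u\|_{V^*}\le C\|\nabla u\|^2$. So \eqref{apriori} gives $\|F\|_{L^1(0,T;V^*)}\le CM_n^3$.

\step{II} Let $\ell\in H$ be orthogonal to $E_n$, with $\|\ell\|\le1$. By (ii),
\[|\la\ell,v\ra|\le\dist_H(v,E_n)\le2\delta_n\|\A^{1/2}v\|\qquad(v\in V),\]
that is, $\|\A^{-1/2}\ell\|\le2\delta_n$. Put $\ell_t:=e^{-t\A}\ell$. By the spectral theorem,
\[\int_0^\infty\|\ell_t\|^2\dd t\le2\delta_n^2,\qquad\int_0^\infty\|\nabla\ell_t\|^2\dd t\le\frac12,\qquad\|\nabla\ell_t\|\le\min\Big\{\frac1{\sqrt t},\frac{2\delta_n}t\Big\}\le\frac{\sqrt{2\delta_n}}{t^{3/4}}.\]
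Expanding $\ell$ in eigenvectors of $\A$, we have for almost every $t$
\[\la u(t),\ell\ra=\la u_0,\ell_t\ra+\int_0^t\la F(s),\ell_{t-s}\ra\dd s+\sum_{k\le N}\int_0^t\la L_ku(s),\ell_{t-s}\ra\dd B^k_s.\]
In $L^1(0,T)$, the first term is at most $C\delta_n$ and the second is at most $CM_n^3\delta_n^{1/2}$. For the third we use the It\^o isometry, with (iii) for the new indices. Its squared norm in $L^2(\Omega\times(0,T))$ is at most
\[\E\int_0^T\|\nabla u\|^2\dd s\int_0^\infty\big(M_n^3\|\ell_t\|^2+2\delta_n^2\|\nabla\ell_t\|^2\big)\dd t\le CM_n^3\delta_n^2.\]
Therefore $\E\int_0^T|\la u,\ell\ra|\dd t\le CM_n^3\delta_n^{1/2}$.

\step{III} For $\varphi\in H$, the vector $(I-\Pi_n)^*\varphi$ is orthogonal to $E_n$ and has norm at most $M_n\|\varphi\|$. Hence
\[\E\int_0^T|\la u^N-\Pi_nu^N,\varphi\ra|\dd t\le CM_n^4e^{-M_n/2}\|\varphi\|\to0.\]
Since $V\subset H$ is compact, for each $\eta>0$ there is $j$ such that $\|w\|\le\eta\|\nabla w\|+\sum_{i\le j}|\la w,g_i\ra|$ on $V$. As $\|\nabla(u^N-\Pi_nu^N)\|\le\|\nabla u^N\|$, it follows that $\E\int_0^T\|u^N-\Pi_nu^N\|\dd t\to0$. By \eqref{Jn}, $v^N:=J_n\Pi_nu^N$ has the required properties.
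\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
\step{I} Fix $\varphi\in\V$. For every $v\in V$,
\begin{equation}\label{tails}
\sum_{\sigma\in\Sigma_n}|\la L_\sigma v,L_\sigma\varphi\ra|\le\Lambda_n[\varphi]_n\|\nabla v\|,\qquad\sum_k\la L_kv,\varphi\ra^2\le[\varphi]^2\|v\|^2,
\end{equation}
and $\sum_n\Lambda_n[\varphi]_n<\infty$ by \eqref{dominate}. Also $|\la(v\cdot\nabla)v,\varphi\ra|\le\|v\|\|\nabla v\|\|\varphi\|_\infty$. So the drift of $\la u^N,\varphi\ra$ is the sum of $\la f,\varphi\ra$ and a term bounded in $L^2(0,T)$, and its quadratic variation has a bounded density. Thus $\la u^N,\varphi\ra$ is tight in $C([0,T])$. As $\V$ is dense in $H$, $u^N$ is tight in $C([0,T];H_w)$. The bound in $L^2(0,T;V)$ then gives tightness in $\mathcal Z$.

\step{II} By the Skorokhod theorem, along a subsequence we may assume that $u^N\to u$ almost surely in $\mathcal Z$, jointly with the Brownian motions. By \eqref{apriori}, the convergence also holds weakly in $L^2(0,T;V)$. Since $\V$ is closed in $V$, the set
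\[\mathcal K:=\Big\{v\in L^2(0,T;\V)\,\Big|\,\int_0^T\|\nabla v\|^2\dd t\le2R^2/\nu\Big\}\]
is weakly compact in $L^2(0,T;V)$, and hence closed in $L^1(0,T;H)$. By Lemma \ref{enforce}, the distance from $u^N$ to $\mathcal K$ in $L^1(0,T;H)$ tends to zero in probability. So $u\in\mathcal K$ almost surely.

We pass to the limit in \eqref{weak} for fixed $\varphi\in\V$. The viscous term and the corrector converge by weak convergence, the tails of the series being controlled by \eqref{tails}. The nonlinear term is the product of a strongly and a weakly convergent factor, since $\varphi$ is bounded. The stochastic integrands $\{-\mathbf 1_{k\le N}\la u^N,L_k\varphi\ra\}_k$ converge in $L^2(0,T;\ell^2)$, so the stochastic integrals converge in probability, by \cite[Lemma 2.1]{DGT11}. Thus \eqref{weak} holds for the filtration generated by $u$ and the limiting Brownian motions. By Proposition \ref{unique}, $u$ is a solution.
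\end{proof}

\section{Uniform-in-\texorpdfstring{$\nu$}{nu} estimates and the inviscid limit}\label{sec5}
Here we use the corrector, rather than the viscosity, as the source of smoothing. We fix $u_0,f,T$ and write $R:=R_T$. Constants may depend on $R$ and $T$, but not on $\nu$.

\subsection{Linear estimates}
For $\nu>0$, let $\A_\nu$ be the self-adjoint operator of the closed form $\nu\|\nabla v\|^2+\frac12[v]^2$ on $\V$. By \eqref{dominate}, the form $\frac12[v]^2$ on $\V$ is closable, and its closure has domain $\HH_1$. Let $\A_0$ be the associated operator, and put $S_\nu(t):=e^{-t\A_\nu}$.

\begin{lemma}\label{semigroup}
For $\nu\ge0$, $\theta\in(0,1]$ and $t\in(0,T]$,
\[\|S_\nu(t)\|_{\LL(H,\HH_\theta)}+\|S_\nu(t)\|_{\LL(\HH_{-\theta},H)}\le Ct^{-\theta/2},\qquad\|S_\nu(t)\|_{\LL(\HH_{-\theta},\HH_\theta)}\le Ct^{-\theta}.\]
If $\theta<\frac12$, then $S_\nu\to S_0$ in $L^2(0,T;\LL(\HH_{-\theta},\HH_\theta))$ as $\nu\to0$.
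\end{lemma}
\begin{proof}
By \eqref{dominate}, $|v|_1\le C(\|v\|+\|\A_\nu^{1/2}v\|)$ uniformly in $\nu$. The bounds follow from the spectral theorem, the first inequality in \eqref{interp}, duality and the semigroup property.

The forms decrease, as $\nu\downarrow0$, to a closable form. By the monotone convergence theorem for forms \cite[Theorem VIII.3.11]{Kat76}, the operators converge in the strong resolvent sense to the operator of its closure. So $S_\nu(t)\to S_0(t)$ strongly in $H$. By the bound with $\theta=1$, interpolation and density, the convergence is strong from $\HH_{-1}$ to $\HH_\theta$. Since $\HH_{-\theta}\subset\HH_{-1}$ is compact, it holds in the norm of $\LL(\HH_{-\theta},\HH_\theta)$. Dominated convergence in $t$ finishes the proof.
\end{proof}

\subsection{Nonlinear estimates}
For $\nu\ge0$, define
\[\Phi_\nu(u)(t):=S_\nu(t)u_0+\int_0^tS_\nu(t-s)\big(f-\NN(u,u)\big)\dd s+\sum_k\int_0^tS_\nu(t-s)L_ku\dd B^k_s.\]

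\begin{definition}\label{defmild}
A \emph{mild solution} with viscosity $\nu\ge0$ is a progressively measurable process
\[u\in L^\infty(\Omega\times(0,T);H)\cap L^2(\Omega\times(0,T);\HH_\theta),\qquad\text{for some }\theta\in(0,\tfrac12),\]
such that $u=\Phi_\nu(u)$ almost everywhere. The case $\nu=0$ is the stochastic Euler equation.
\end{definition}

All terms make sense by \eqref{zero} and Lemma \ref{semigroup}. For $\nu>0$, a solution $u^\nu$ of \eqref{NS} is a mild solution, as one sees by testing \eqref{weak} with the eigenvectors of $\A_\nu$.

\begin{prop}\label{uniform}
Let $q\ge2$ and $0<\theta<\min\{\frac12,\frac2q\}$. Then $\sup_{\nu>0}\E\int_0^T|u^\nu|_\theta^q\dd t<\infty$. If $f\in L^r(0,T;H)$ with $r>1$, then almost surely $u^\nu\in C((0,T];\HH_\theta)$ for small $\theta>0$.
\end{prop}
\begin{proof}
\step{I} Let $y(t):=(\E|u^\nu(t)|_\theta^q)^{1/q}$. By \eqref{interp} and \eqref{apriori}, $y\in L^q(0,T)$. Let $y_0(t)$ be the $\HH_\theta$-norm of $S_\nu(t)u_0+\int_0^tS_\nu(t-s)f\dd s$. Since $t^{-\theta/2}\in L^q(0,T)$, we have $\|y_0\|_{L^q}\le C$. The Burkholder--Davis--Gundy and Minkowski inequalities, \eqref{zero} and the bound $\|u^\nu\|\le R$ give
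\[y(t)\le y_0(t)+C\int_0^t(t-s)^{-\theta}y(s)\dd s+C\Big(\int_0^t(t-s)^{-2\theta}y(s)^2\dd s\Big)^{1/2}.\]
By Young's inequality,
\[\|e^{-\beta t}y\|_{L^q}\le C+C(\beta^{\theta-1}+\beta^{\theta-1/2})\|e^{-\beta t}y\|_{L^q}.\]
Taking $\beta$ large proves the uniform bound.

\step{II} Take $q=8$ and $\theta<\min\{\frac14,2(1-\frac1r)\}$. The term $S_\nu(t)u_0$ is continuous in $\HH_\theta$ for $t>0$. The convolution of two functions with conjugate integrability exponents is continuous. This covers the terms containing $f$ and $\NN(u^\nu,u^\nu)$. By the factorization formula \cite[Section 5.3]{DZ14}, the stochastic term is a constant multiple of
\[\int_0^t(t-s)^{-3/4}S_\nu(t-s)Y(s)\dd s,\qquad Y(s):=\sum_k\int_0^s(s-s')^{-1/4}S_\nu(s-s')L_ku^\nu\dd B^k_{s'}.\]
Since $t^{-1/2-\theta}$ is integrable, $\E\int_0^T\|Y\|^8\dd s\le C\,\E\int_0^T|u^\nu|_\theta^8\dd s<\infty$. Since $t^{-3/4-\theta/2}\in L^{8/7}(0,T)$, this term is continuous in $\HH_\theta$ as well.
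\end{proof}

\begin{lemma}\label{stable}
Let $\nu\ge0$ and $\theta\in(0,\frac12)$. Let $u,u'\in L^2(\Omega\times(0,T);\HH_\theta)$ be progressively measurable, with $\|u\|\le R$. Suppose that $u=\Phi_\nu(u)$ and $u'=\Phi_\nu(u')+\varrho$. For $K>0$, let
\[\tau_K:=T\wedge\inf\Big\{t\,\Big|\,\int_0^t|u'|_\theta^2\dd s\ge K\Big\}.\]
Then $\E\int_0^{\tau_K}|u-u'|_\theta^2\dd t\le C_K\,\E\int_0^T|\varrho|_\theta^2\dd t$, where $C_K$ depends only on $K,R,T,\theta$ and the noise.
\end{lemma}
\begin{proof}
Let $w=u-u'$, so that $\NN(u,u)-\NN(u',u')=\NN(u,w)+\NN(w,u')$. By \eqref{zero}, this has $\HH_{-\theta}$-norm at most $C(R+|u'|_\theta)|w|_\theta$. For $t\le\tau_K$, the Cauchy--Schwarz inequality bounds the squared $\HH_\theta$-norm of its convolution with $S_\nu$ by $C(R^2T+K)\int_0^t(t-s)^{-2\theta}|w|_\theta^2\dd s$. With the It\^o isometry for the stochastic term, the function $y(t):=\E[\mathbf 1_{t\le\tau_K}|w(t)|_\theta^2]$ satisfies
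\[y(t)\le3\,\E|\varrho(t)|_\theta^2+C_K\int_0^t(t-s)^{-2\theta}y(s)\dd s.\]
Multiply by $e^{-\beta t}$, integrate, and take $\beta$ large.
\end{proof}

\section{Proof of Theorems \ref{MT} and \ref{MT2}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{MT}]
Take the noise of Section \ref{sec3}, which satisfies \eqref{small}. Proposition \ref{conv} gives a solution on $[0,T]$ on some stochastic basis, and Proposition \ref{unique} gives pathwise uniqueness. By the Yamada--Watanabe theorem \cite{RSZ08}, there is a solution on every stochastic basis, and its law is unique. Solutions for different $T$ agree, so the solution is global. Proposition \ref{unique} now gives part 1 and \eqref{serrin}. The continuity in part 2 follows from Proposition \ref{uniform} and the first bound in \eqref{zero}. Part 3 follows from Proposition \ref{conv} and uniqueness in law.

For part 4, fix $i$ and let $\epsilon\le1/i$, so that $i\le n_0$. By \eqref{delta}, \eqref{close} and \eqref{noisebasis},
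\[\|e_i-g_i\|_X\le\epsilon,\qquad[e_i]\le\sum_n\Lambda_n[e_i]_n\le\epsilon.\]
Take $\varphi=e_i$ in \eqref{weak}. The bounds \eqref{apriori} do not depend on $\epsilon$. By \eqref{tails}, the corrector and the martingale are $O(\epsilon)$ in $L^2(\Omega;C([0,T]))$. So is the error made by replacing $e_i$ with $g_i$ in the other terms. As in the proof of Proposition \ref{conv}, the laws of $u$ are tight in $\mathcal Z$ along any sequence $\epsilon\to0$. Every limit satisfies the deterministic weak formulation for all $g_i$, and hence for all $\varphi\in V$. The energy inequality passes to the limit by lower semicontinuity. The last assertion follows from weak--strong uniqueness: a bounded Leray--Hopf solution is the only one with its data \cite[Theorem V.1.5.1]{Soh01}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
Fix $\theta=\frac14$. The uniform bound in part 1 follows from Proposition \ref{uniform} and \eqref{zero}. Apply Lemma \ref{stable} to $u=u^\nu$ and $u'=u^{\nu'}$, with $\varrho=\Phi_{\nu'}(u')-\Phi_\nu(u')$. By \eqref{zero}, Young's inequality, the It\^o isometry and Proposition \ref{uniform},
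\[\E\int_0^T|\varrho|_\theta^2\dd t\le C\|S_\nu-S_{\nu'}\|^2_{L^2(0,T;\LL(\HH_{-\theta},\HH_\theta))},\qquad\PP\{\tau_K<T\}\le C/K.\]
By Lemma \ref{semigroup}, as $\nu\to0$ the family $u^\nu$ is Cauchy in measure on $\Omega\times(0,T)$, with values in $\HH_\theta$. Let $u^0$ be the limit. By the uniform bounds, the convergence holds in $L^2(\Omega\times(0,T);\HH_\theta)$ and in every $L^q(\Omega\times(0,T);C(\overline D))$, and $\|u^0\|\le R$. By \eqref{zero} and Lemma \ref{semigroup}, we can pass to the limit in $u^\nu=\Phi_\nu(u^\nu)$. So $u^0$ is a mild solution with $\nu=0$. Uniqueness follows from Lemma \ref{stable} with $\varrho=0$ and $K\to\infty$, after decreasing $\theta$ if necessary.

For part 2, let $f=0$ and $\|u_0\|<1$. Apply Lemma \ref{stable} with $R=1$, $u'=0$ and $\varrho=-S_\nu(\cdot)u_0$, so that $\tau_K=T$. The energy is non-increasing, so
\[T\,\E\|u^\nu(T)\|^2\le C\,\E\int_0^T|u^\nu|_\theta^2\dd t\le C_1|u_0|_{-\theta}^2,\]
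with $C_1$ independent of $\nu$ and $u_0$. By \eqref{energy}, the claim holds on the open set where $\|u_0\|<1$ and $2C_1|u_0|^2_{-\theta}<T\|u_0\|^2$. This set contains $g_i/2$ for large $i$, because $H\subset\HH_{-\theta}$ is compact.
\end{proof}

\appendix
\section{Solenoidal corrections near a polygonal set}\label{appA}
We prove Lemma \ref{thin}. After subdivision, the segments of $\Gamma$ meet only at their endpoints.

\step{I} Fix a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\rho$ be the distance to a point or to a line, and put $\chi_t:=\zeta(t\log(1/\rho))$ for small $t>0$. Then $\rho|\nabla\chi_t|+\rho^2|\nabla^2\chi_t|\le Ct$. Let $A$ be smooth and zero where $\rho=0$. On bounded sets, $\phi_t:=\curl(\chi_tA)$ satisfies
\[|\phi_t|\le|\curl A|+Ct,\qquad|\nabla\phi_t|\le C\mathbf 1_{\{\rho<e^{-1/t}\}}+Ct\rho^{-1}\mathbf 1_{\{e^{-2/t}<\rho<e^{-1/t}\}}.\]
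Hence $\|\nabla\phi_t\|^2\le Ct$ there. Moreover, $\phi_t=\curl A$ for $\rho<e^{-2/t}$, and $\phi_t=0$ for $\rho>e^{-1/t}$.

\step{II} Apply Step I at each endpoint, with the potential \eqref{potential} of $\psi$. Let $\phi^0\in\DD$ be the sum of the resulting fields, for a fixed small $t$. Their supports are disjoint. The field $\phi^0$ vanishes near $Z$, because $\psi=0$ near the endpoints that lie in $Z$. We have $\|\nabla\phi^0\|\le\eta/4$ and $\|\phi^0\|_\infty\le\max_\Gamma|\psi|+\eta/4$. The field $\psi':=\psi-\phi^0$ vanishes near the endpoints and near $\Gamma\cap Z$, and $\max_\Gamma|\psi'|\le2\max_\Gamma|\psi|+\eta/4$.

\step{III} Consider one segment, and take coordinates in which it lies on the $x_3$-axis. On a thin cylinder around it, put $y=(x_1,x_2,0)$ and
\[\psi^s(x):=(s\psi_1',\,s\psi_2',\,s^2\psi_3')(sx_1,sx_2,x_3),\qquad A:=\int_0^1s^{-1}\psi^s\times y\dd s.\]
Each $\psi^s$ is divergence-free, so
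\[\curl(\psi^s\times y)=(\psi^s_1,\psi^s_2,2\psi^s_3)+(y\cdot\nabla)\psi^s=s\,\partial_s\psi^s.\]
Thus $\curl A=\psi'$. The field $A$ is smooth. It vanishes on the axis, and on every cross-sectional disc on which $\psi'$ vanishes. So for small $t$, the field $\curl(\chi_tA)$, extended by zero outside the cylinder, lies in $\DD$, equals $\psi'$ near the segment, and vanishes near $Z$ and near the other segments. The fields built for different segments have disjoint supports when $t$ is small. Adding them to $\phi^0$ gives the required $\phi$. \qed

\section{Proof of Proposition \ref{sharp}}
Suppose that $K$ exists. The solutions are continuous in $H$ and lie in $\V$ at almost all times, so $\V$ is dense in $H$. Since $\|(u\cdot\nabla)u\|_{V^*}\le\|u\|\|u\|_\infty$, the It\^o formula applies as in Proposition \ref{unique}, and $\|u(t)\|\le1$. Let $\A$ be the operator of the closed form $\|\nabla v\|^2+\frac12[v]^2$ on $\V$.

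Let $x_0$ be a Lebesgue point of $\kappa$ in the given ball. Let $U\in C_c^\infty(B(0,1))$ be divergence-free with $\|U\|=1$. For small $h$, take $u_0:=h^{-3/2}U((x-x_0)/h)$. Then
\[\|\A^{1/2}u_0\|^2\le\int(1+\kappa)|\nabla u_0|^2\dd x\le Ch^{-2}.\]
The same bound holds for $e^{-s\A}u_0$, and $\la e^{-t\A}u_0,u_0\ra\ge1-Cth^{-2}$. Test the equation at time $s$ with $e^{-(t-s)\A}u_0$. The martingale has bounded quadratic variation, so for $t\le1$,
\[\E\la u(t),u_0\ra\ge1-Cth^{-2}-Ch^{-1}\E\int_0^t\|u\|_\infty\dd s\ge1-Cth^{-2}-Ch^{-1}\sqrt{Kt}.\]
This is at least $\frac12$ for $t\le ch^2$, with $c>0$ independent of $h$. Since $\|u_0\|_1\le Ch^{3/2}$, we get $\E\|u(t)\|_\infty\ge c'h^{-3/2}$ for these $t$. Therefore $K\ge c\,c'^2h^{-1}$, which fails for small $h$. \qed

\begin{thebibliography}{BMX23}
\small
\bibitem[Agr26a]{Agr26a} A. Agresti. Global smooth solutions by transport noise of 3D Navier--Stokes equations with small hyperviscosity. \emph{Ann. Probab.}, to appear. arXiv:2406.09267.
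\bibitem[Agr26b]{Agr26b} A. Agresti. On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140, 2026.
\bibitem[ABL26]{ABL26} A. Agresti, F. Butori and E. Luongo. Global smooth solutions by high mode Lie-transport noise for logarithmically hyperdissipative Navier--Stokes equations. arXiv:2606.28575, 2026.
\bibitem[ABC22]{ABC22} D. Albritton, E. Bru\'e and M. Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.}, 196:415--455, 2022.
\bibitem[ABC23]{ABC23} D. Albritton, E. Bru\'e and M. Colombo. Gluing non-unique Navier--Stokes solutions. \emph{Ann. PDE}, 9, 2023.
\bibitem[Bag23]{Bag23} M. Bagnara. A suitable nonlinear Stratonovich noise prevents blow-up in the Euler equations and other SPDEs. arXiv:2312.10446, 2023.
\bibitem[BMX23]{BMX23} M. Bagnara, M. Maurelli and F. Xu. No blow-up by nonlinear It\^o noise for the Euler equations. arXiv:2305.09852, 2023.
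\bibitem[BB98]{BB98} M. Bellieud and G. Bouchitt\'e. Homogenization of elliptic problems in a fiber reinforced structure. Non local effects. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 26:407--436, 1998.
\bibitem[CS03]{CS03} M. Camar-Eddine and P. Seppecher. Determination of the closure of the set of elasticity functionals. \emph{Arch. Ration. Mech. Anal.}, 170:211--245, 2003.
\bibitem[DZ14]{DZ14} G. Da Prato and J. Zabczyk. \emph{Stochastic Equations in Infinite Dimensions}. Second edition, Cambridge University Press, 2014.
\bibitem[DGT11]{DGT11} A. Debussche, N. Glatt-Holtz and R. Temam. Local martingale and pathwise solutions for an abstract fluids model. \emph{Phys. D}, 240:1123--1144, 2011.
\bibitem[FGL22]{FGL22} F. Flandoli, L. Galeati and D. Luo. Eddy heat exchange at the boundary under white noise turbulence. \emph{Phil. Trans. R. Soc. A}, 380:20210096, 2022.
\bibitem[FG95]{FG95} F. Flandoli and D. Gatarek. Martingale and stationary solutions for stochastic Navier--Stokes equations. \emph{Probab. Theory Relat. Fields}, 102:367--391, 1995.
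\bibitem[FL21]{FL21} F. Flandoli and D. Luo. High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Relat. Fields}, 180:309--363, 2021.
\bibitem[Gal20]{Gal20} L. Galeati. On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 8:833--868, 2020.
\bibitem[G\v S17]{GS17} I. Gy\"ongy and D. \v Si\v ska. It\^o formula for processes taking values in intersection of finitely many Banach spaces. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 5:428--455, 2017.
\bibitem[JR26]{JR26} S. Jiao and M. Romito. Delayed blow-up in 3D fluids via pseudo-transport noise. arXiv:2605.28194, 2026.
\bibitem[Kat76]{Kat76} T. Kato. \emph{Perturbation Theory for Linear Operators}. Second edition, Springer, 1976.
\bibitem[RSZ08]{RSZ08} M. R\"ockner, B. Schmuland and X. Zhang. Yamada--Watanabe theorem for stochastic evolution equations in infinite dimensions. \emph{Condens. Matter Phys.}, 11:247--259, 2008.
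\bibitem[Soh01]{Soh01} H. Sohr. \emph{The Navier--Stokes Equations: An Elementary Functional Analytic Approach}. Birkh\"auser, 2001.
\bibitem[Ye26]{Ye26} Y. Ye. High-probability global existence in $H^{1/2}$ for 3D Navier--Stokes with transport noise. arXiv:2612.31987, 2026.
\bibitem[Zha26]{Zha26} M. Zhao. Delayed blow-up by transport noise for the 3D Navier--Stokes equation with Navier-slip boundary conditions. arXiv:2606.19060, 2026.
\end{thebibliography}
\end{document}
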